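\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\Cay}{\mathsf C}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Strong scars in polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Laplace eigenfunctions of a polygon can concentrate all of their mass on a single line segment. We exhibit a five-parameter family of twelve-sided polygons whose generic member has an ergodic billiard flow and a sequence of Neumann eigenfunctions of this kind. The same concentration occurs in the octagon formed by two congruent offset rectangles, for every irrational relative offset and almost every height. In particular, quantum limits of polygons need not be absolutely continuous, and an open set may meet every maximal periodic tube without controlling eigenfunctions. The segment passes through two vertices, and weak diffraction at these vertices creates an attractive potential along it. The main tool is a result on the range of an almost periodic function which gives the strength of this potential.
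\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the extent to which eigenfunctions of a polygon $P\subset\RR^2$ can localise at high energy. By a \emph{quantum limit} we mean a weak limit of the measures $|u_n|^2\,dx\,dy$ on $\overline P$, where the $u_n$ are $L^2$-normalised eigenfunctions with eigenvalues tending to infinity.

In a rectangle there is little room for localisation. The eigenfunctions are bounded in $L^4$ by Zygmund's argument \cite{Zy}, so quantum limits are absolutely continuous; see \cite{Jak,AM} for tori of any dimension. Moreover, every non-empty open set $U$ controls eigenfunctions \cite{Jaf}, in the sense that
\begin{equation}\label{eq:control}
\int_U|u|^2\ge c(U)\int_P|u|^2 .
\end{equation}

For an arbitrary polygon, with Dirichlet or Neumann conditions, Hassell, Hillairet and Marzuola \cite{HHM} proved \eqref{eq:control} when $U$ is a neighbourhood of the vertices. Ceki\'c, Georgiev and Mukherjee \cite{CGM} extended this to convex polyhedra. Both proofs rest on a principle going back to Burq and Zworski \cite{BZ} and Marzuola \cite{M}: eigenfunctions cannot concentrate inside a periodic tube, that is, a family of parallel periodic orbits, while staying away from its boundary (see \cite[Theorem 6.2]{CGM}). This excludes concentration on a periodic orbit that misses the vertices. For rational polygons one also knows that a density one subsequence equidistributes \cite{MR}.

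These results leave open what happens on the boundary of a maximal tube, which passes through vertices. The picture proposed by Bogomolny and Schmit \cite{BS} is that diffraction acts there as a Dirichlet condition and pushes mass away. We prove that it can also do the opposite, and attract all of the mass. In the terminology of \cite{RS}, this produces a \emph{strong scar}.

For $0<a<\pi/2$ and $w>0$, let $R=(-a,\pi-a)\times(0,w)$ and consider the octagon
\[
Z(a,w)=R\cup\big((-a,a)\times\{0\}\big)\cup(-R).
\]
Next, let $\mathcal A\subset\RR^5$ be the set of $(a,b,w,l,\alpha)$ with $0<2a<b<\pi/4$, $w,l>0$ and $0<\alpha<\pi/2$. For these parameters we attach two ``chimneys'' $\pm N$ with slanted ends, where
\[
N=\{(x,y): -a<x<b-a,\ \ w\le y<w+l+(b-a-x)\tan\alpha\}.
\]
The result is a simple polygon $P(a,b,w,l,\alpha)=Z(a,w)\cup N\cup(-N)$ with twelve sides (Figure \ref{fig}).

\begin{figure}[h]
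\centering
\begin{tikzpicture}[scale=0.95]
\draw (1,0)--(2,0)--(2,1.2)--(-1,1.2)--(-1,0)--(-2,0)--(-2,-1.2)--(1,-1.2)--cycle;
\draw[red,very thick] (-2,0)--(2,0);
\node[above] at (0,0) {$\Sigma$};
\begin{scope}[xshift=6.5cm]
\draw (0.3,0)--(2.7,0)--(2.7,1)--(0.4,1)--(0.4,1.4)--(-0.3,1.8)--(-0.3,0)--(-2.7,0)--(-2.7,-1)--(-0.4,-1)--(-0.4,-1.4)--(0.3,-1.8)--cycle;
\draw[red,very thick] (-2.7,0)--(2.7,0);
\node[above] at (1.2,0) {$\Sigma$};
\end{scope}
\end{tikzpicture}
\caption{The two families of polygons and the segment $\Sigma$.}\label{fig}
\end{figure}

Write $\psi_{m,K}$ for the function $\cos(mx)e^{-K|y|}$, normalised in $L^2$. We call one of these polygons \emph{scarred} if it has normalised Neumann eigenfunctions $u_n$ such that
\[
\|u_n-\psi_{m_n,K_n}\|_{L^2}\to0,\qquad K_n\to\infty,\qquad m_n/K_n\to\infty .
\]
In that case
\begin{equation}\label{eq:limit}
|u_n|^2\,dx\,dy\ \rightharpoonup\ \frac1{2\pi}\big(\mathbf 1_{[-a,\pi-a]}+\mathbf 1_{[a-\pi,a]}\big)(x)\,dx\otimes\delta_0(dy).
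\end{equation}
This measure is carried by the segment $\Sigma=[a-\pi,\pi-a]\times\{0\}$, which consists of two sides and the diagonal joining them. The segment separates the two tubes of horizontal periodic orbits filling $R$ and $-R$. Our main result is the following.

\begin{theorem}\label{thm:main}
For a dense $G_\delta$ set of parameters in $\mathcal A$, the polygon $P(a,b,w,l,\alpha)$ is scarred and its billiard flow is ergodic with respect to the Liouville measure.
\end{theorem}

For the octagons, which are rational polygons, we can say more about the parameters.

\begin{theorem}\label{thm:oct}
If $a/\pi$ is irrational, then $Z(a,w)$ is scarred for almost every $w>0$.
\end{theorem}

\begin{corollary}
Let $P$ be scarred.
\begin{enumerate}
\item $P$ has a singular quantum limit, and its normalised eigenfunctions are unbounded in $L^p$ for every $p>2$.
\item For $0<\eta<w$, the set $U=P\cap\{|y|>\eta\}$ meets every maximal periodic tube, but \eqref{eq:control} fails. Hence the Schr\"odinger equation is not observable from $U$ in any time.
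\end{enumerate}
\end{corollary}

Indeed, the only trajectories staying in $\{|y|\le\eta\}$ are horizontal, and the rest follows from \eqref{eq:limit}. Neumann eigenfunctions lift to the double of $P$, to the translation surface obtained by unfolding $Z(a,w)$, and to the prisms $P\times(0,1)^{d-2}$. We therefore also obtain closed flat surfaces with eigenfunctions concentrating on finitely many saddle connections, and polyhedra of every dimension with singular quantum limits.

We know of no earlier example of a polygon with a singular quantum limit. Concentration on an unstable closed geodesic occurs on surfaces of revolution \cite{CP}, where the flow is integrable. Strong scars are also known for quantum cat maps \cite{FND} and for star graphs \cite{BKW}. For the stadium, Hassell \cite{H} disproved quantum unique ergodicity for almost every length (see also \cite{LL}). For almost every stretched stadium, Li and Zworski \cite{LZ} recently found eigenfunctions concentrating on the family of bouncing ball orbits. For rational polygons, quasimodes localised in momentum were constructed in \cite{FU}.

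\subsection{An outline of the argument}
If $ma\in2\pi\ZZ$ for an integer $m$, then $\cos(mx)$ is an eigenfunction of the octagon, and it is not diffracted at all. Suppose instead that $ma$ misses $2\pi\ZZ$ by a small amount $\delta$. The mismatch across $\Sigma$ excites the transverse modes $m-q$ of the rectangles, with amplitudes of order $\delta$. For $q>0$ these modes cross the rectangles and return, acquiring in each crossing a phase close to $e^{iT\sqrt q}$, where $T=w\sqrt{2m}$. Their effect on the mode $m$ is that of a delta potential on $\Sigma$, of strength $\sqrt{2m}\,\delta^2M$, where $M$ is a function of the phases. When $\delta$ is of order $m^{-1/4}$, the excited modes have small amplitude while the potential remains of order one. If $M$ is negative, the potential has a bound state $e^{-K|y|}$.

Two steps turn this picture into a proof. The first is to show that $M$, which is well defined for $\Im T>0$, takes values with argument arbitrarily close to $-\pi$. The difficulty is that the phases cannot be chosen independently, since $\sqrt{k^2q}=k\sqrt q$. We overcome it through an extremal problem for entire functions with prescribed zeros.

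The second step is to pass from complex heights to true eigenfunctions of real polygons. Varying the shape in order to separate eigenvalues is Hassell's idea \cite{H}. Complexifying a stretching parameter and returning to the real axis by harmonic measure is the method of \cite{LZ}, and is related to spectral averaging for random operators. Here we use it on intervals of length of order $m^{-1/2}$, and apply it to the trace of the resolvent. This identifies individual eigenfunctions in $L^2$.

\subsection{Open questions}
Our argument needs the Neumann condition on the two sides contained in $\Sigma$, and it needs reflex vertices. We do not know whether strong scars exist for the Dirichlet problem in a polygon, or in a convex polygon. The proof gives no growth rate for $K_n$, and no explicit parameter for which Theorem \ref{thm:main} holds.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the elementary tools. In Section \ref{sec:model} we define the function $M$ and study its range. In Section \ref{sec:res} we compute the resolvent at complex heights. In Section \ref{sec:proof} we prove Theorem \ref{thm:oct}, which is the simpler case, and then Theorem \ref{thm:main}.

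\section{Preliminaries}\label{sec:prelim}

\subsection{Functions of exponential type}
Let $\mathcal E_t$ be the space of Fourier transforms of distributions supported in $[-t,t]$. These are the entire functions of exponential type at most $t$ with polynomial growth on $\RR$. Let $\cP_t\subset\mathcal E_t$ be the Hilbert space with norm
\[
\|F\|^2=\int_\RR\langle\xi\rangle^{-1/2}|F(\xi)|^2\,d\xi,\qquad\langle\xi\rangle=(1+\xi^2)^{1/2}.
\]
By dilation and mollification, the space $\mathcal D_t$ of Fourier transforms of $C_c^\infty(-t,t)$ is dense in $\cP_t$. If the product of $F\in\cP_t$ with a rational function bounded at infinity is entire, then it lies in $\cP_t$.

\begin{lemma}\label{lem:samp}
Let $F\in\mathcal E_t$ and $\Xi=\xi_0+s\ZZ\subset\RR$.
\begin{enumerate}
\item We have $|F(\xi)|\le Ce^{C|\xi|}\|F\|$ on $\CC$, and $\sum_{\xi\in\Xi}\langle\xi\rangle^{-1/2}|F(\xi)|^2\le C\|F\|^2$. If $st<\pi$, this sum is comparable to $\|F\|^2$, and $\sup_\RR|F|/\langle\xi\rangle\le C\sup_\Xi|F|/\langle\xi\rangle$.
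\item For $a>0$ and $\delta\in\RR$, multiplying $F$ by $\sin(a\xi-\delta)$ changes $\|F\|$ and $\sup_\RR|F|/\langle\xi\rangle$ by at most a constant factor.
\item If $st<\pi$ and $F$ vanishes at all positive points of $\Xi$ that are not perfect squares, then $F=0$.
\end{enumerate}
The constants are locally uniform in $t$ and $a$, and independent of $\delta$.
\end{lemma}

\begin{proof}
Choose $\chi$ whose Fourier transform is a smooth cut-off equal to $1$ near $[-t,t]$. Then $F(\xi)=\int_LF(\eta)\chi(\xi-\eta)\,d\eta$ for every horizontal line $L$. If $st<\pi$, we may take the cut-off supported in $(-\pi/s,\pi/s)$, and Poisson summation gives $F(\xi)=s\sum_{\eta\in\Xi}F(\eta)\chi(\xi-\eta)$. Since $\chi$ decays rapidly on horizontal lines, (1) follows. It also follows that both norms in (2) may be computed on the line $\Im\xi=1$, where the sine is bounded above and below. For (3), apply Carlson's theorem to $F(\xi)\sin(\pi\sqrt\xi)/\sqrt\xi$. That theorem says that an entire function of type less than $\pi/s$ which vanishes on $\Xi\cap(0,\infty)$ is zero (see \cite{Le}).
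\end{proof}

\subsection{Coercive forms}
We use the same letter for a sesquilinear form and its quadratic form. A bounded form $\cN$ on a Hilbert space is \emph{coercive} if $\Re(\omega\,\cN(F))\ge c\|F\|^2$ for some $|\omega|=1$ and $c>0$. Our forms will be sums of squares of moduli, with coefficients in a sector $0\le\arg\le\pi-\theta$. Such a sum is coercive as soon as it becomes so when the coefficients are replaced by their moduli.

For a functional $e\neq0$, the Lax--Milgram lemma gives a unique $F$ with $\cN(F,\Phi)=\overline{e(\Phi)}$ for all $\Phi$. We write $\cN^{-1}[e]=e(F)$. This number is the complex conjugate of $\cN(F)$, so it is not zero.

The function $\Cay(\zeta)=i(1+\zeta)/(1-\zeta)$ maps the unit disc to the upper half-plane, with $\Cay(e^{2i\phi})=-\cot\phi$ and $\Cay(-e^{2i\phi})=\tan\phi$. Since $-\cot(x+iy)$ is a positive multiple of $-\sin2x+i\sinh2y$, we have
\begin{equation}\label{eq:sector}
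\arg(-\cot\phi),\ \arg(\tan\phi)\in[\arg\phi,\ \pi-\arg\phi]\qquad\text{if }0<\arg\phi<\pi/2 .
\end{equation}

\subsection{Two elementary estimates}

\begin{lemma}\label{lem:harm}
Let $t_0\in\RR$, and let $U\ge0$ be continuous on $\{|t-t_0|\le2\rho,\ \Im t\ge0\}$ and harmonic inside. Then the mean of $U$ over $(t_0-\rho,t_0+\rho)$ is at most $C_0U(t_0+i\rho)$, where $C_0\ge1$ is an absolute constant.
\end{lemma}

\begin{proof}
Rescale to $\rho=1$. The Poisson kernel of the half-disc at $t_0+i$ is bounded below on this interval.
\end{proof}

\begin{lemma}\label{lem:ode}
If $u''=su$ on $(0,L)$ with $s\in\RR$, then
\[
\int_0^L|u|^2\le C\int_{(0,\rho)\cup(L-\rho,L)}|u|^2,
\]
where $C$ depends only on an upper bound for $L/\rho$.
\end{lemma}

\begin{proof}
For $s\ge0$ the function $|u|^2$ is convex. For $s<0$ use the explicit solution when $|s|\rho^2$ is large, and compactness otherwise.
\end{proof}

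\section{A model problem with almost periodic coefficients}\label{sec:model}

Throughout this section $a/\pi$ is irrational, and we write $F^\sharp(\xi)=\sin(a\xi)F(\xi)$. We treat two cases together.
\begin{itemize}
\item In the \emph{closed case}, which models the octagon, $0<a<\pi/2$. We set $p=1$ and $\cQ=\cP_a\times\{0\}$.
\item In the \emph{open case}, which models the polygon with chimneys, we are given $0<2a<b<\pi/4$ and $\vartheta\in[\frac14,\frac34]$. We set $p=2$ and $\cQ=\{(F,G)\in\cP_a\times\cP_b:G(0)=0\}$.
\end{itemize}

The letter $d$ always denotes a squarefree positive integer. Let $\zeta=(\zeta_d)$ be a complex sequence with $\sup|\zeta_d|<1$. Put $n^\pm_q=\Cay(\pm\zeta_d^k)$ if $q=k^2d>0$, and $n_q^\pm=1$ if $q<0$. Put also $n(\xi)=i$ for $\xi>0$ and $n(\xi)=1$ for $\xi<0$. We define a form on $\cQ$ by
\begin{equation}\label{eq:model}
\cN_\zeta\big((F,G)\big)=\sum_{q\in\ZZ\setminus0}\sum_\pm\frac{n_q^\pm}{2\sqrt{|q|}}\,|F^\sharp(q)\pm G(q)|^2+\frac\pi b\sum_{\xi\in\frac\pi b(\vartheta+\ZZ)}\frac{n(\xi)}{\sqrt{|\xi|}}\,|G(\xi)|^2,
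\end{equation}
where the last sum is absent in the closed case. By Lemma \ref{lem:samp}, it is bounded and coercive. Writing $e_\xi$ for the functional $F\mapsto F(\xi)$, we set
\[
M(\zeta)=\cN_\zeta^{-1}[e_0].
\]
Then $0\le\arg\overline{M(\zeta)}<\pi$, and $M$ is holomorphic in each $\zeta_d$. For each $c<1$, it is continuous on $\{\sup|\zeta_d|\le c\}$ under coordinatewise convergence. Indeed, the Lax--Milgram solutions stay bounded, and their weak limits solve the limiting equation.

For $\Im T>0$ let $\zeta(T)=(e^{iT\sqrt d})_d$. The aim of this section is the following result. Recall that a subset of $\RR$ is \emph{relatively dense} if it meets every interval of some fixed length.

\begin{theorem}\label{thm:range}
For every $\gamma>0$ there are $\sigma>0$ and $M_0>0$ such that the set
\[
\mathcal T=\big\{T\in\RR:\ |M(\zeta(T+i\sigma))/M_0+1|<\gamma\big\}
\]
is relatively dense.
\end{theorem}

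The idea is to use many of the variables $\zeta_d$ to force zeros on $F$. On the remaining functions, $e_0$ is almost parallel to $e_1$. The single term $q=1$ of \eqref{eq:model} can then be made to determine the argument of $M$.

\subsection{An extremal problem}
Let $\mathcal O$ be the set of positive integers congruent to $1$ modulo $p$. For an integer $Q\ge3$, put
\[
\mathcal Z_Q=\{k^2d\in\mathcal O:2\le d\le Q\},\qquad\mathcal S=\{k^2\in\mathcal O:k\ge2\},\qquad\cP^Q=\{F\in\cP_a:F|_{\mathcal Z_Q}=0\}.
\]
For $\Lambda\ge0$ we equip $\cP^Q$ with the norm
\[
\|F\|_\Lambda^2=\int|F|^2d\mu_\Lambda,\qquad\mu_\Lambda=\sum_{q\in2p\ZZ}\langle q\rangle^{-1/2}\delta_q+\Lambda\sum_{q\in\mathcal S}\frac{\sin^2(qa)}q\,\delta_q .
\]
Since $2pa<\pi$, this norm is equivalent to $\|F\|$, and $\|F\|_\Lambda\ge c\|F\|$ uniformly in $\Lambda$. We denote by $\|e_\xi\|$ the norm of $e_\xi$ on $(\cP^Q,\|\cdot\|_\Lambda)$.

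\begin{lemma}\label{lem:par}
Fix $A>0$. For each $Q$ there is $\Lambda>0$ with $\Lambda\|e_1\|^2=A$. For this choice $e_0\ne0$, and $\dist(e_0,\CC e_1)/\|e_0\|\to0$ as $Q\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\|e_1\|\ge e^{-CQ}$, uniformly in $\Lambda$.} As in the moment method of control theory \cite{FR}, we combine a canonical product with a multiplier. The product $\Phi(\xi)=\prod_{q\in\mathcal Z_Q\cup\mathcal S}(1-\xi/q)$ satisfies
\[
|\Phi(\xi)|\le\prod_{d\le Q}\prod_{k\ge1}\Big(1+\frac{|\xi|}{k^2d}\Big)\le e^{2\pi\sqrt{Q|\xi|}},\qquad\Phi(1)\ge\exp\Big(-2\sum_{d\le Q}\sum_{k\geq1}\frac1{k^2d}\Big)\ge Q^{-C}.
\]
Using a Gevrey cut-off, fix $\Psi\in\mathcal D_a$ with $\Psi(0)=1$ and $|\Psi(\xi)|\le Ce^{-|\xi|^{2/3}}$ on $\RR$. Then $F(\xi)=\Phi(\xi)\Psi(\xi/Q)^Q$ has type at most $a$, and for real $s$
\[
|F(Qs)|\le C^Q\exp\big(Q(2\pi|s|^{1/2}-|s|^{2/3})\big).
\]
As $F$ vanishes on $\mathcal S$, we get $\|F\|_\Lambda\le e^{CQ}$. Since $F(0)=1$ and $|F(1)|\ge Q^{-C}$ for large $Q$, the claim follows, and also $e_0\neq0$. Smaller values of $Q$ are covered by monotonicity. The continuous function $\Lambda\|e_1\|^2$ therefore runs from $0$ to $\infty$, and takes the value $A$.

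\emph{Step 2: for fixed $q\in\mathcal S$ and large $Q$, we have $\|e_q\|\le C_qQ^{-1}\|e_1\|$, uniformly in $\Lambda$.} We may assume $\|e_q\|\ge\|e_1\|/Q\ge e^{-CQ}$. Let $F$ be the unit vector with $F(q)=\|e_q\|$. By uniqueness it is real on $\RR$, and it is orthogonal to the functions vanishing at $q$.

Call \emph{free} the zeros of $F$ that remain after one zero is removed at each point of $\mathcal Z_Q$. We locate them by the classical argument for orthogonal polynomials and de Branges spaces \cite{dB}. Suppose that two free zeros $\xi_1,\xi_2$ are either non-real and conjugate, or real (possibly equal) with no atom of $\mu_\Lambda$ strictly between them. Then
\[
\tilde F(\xi)=F(\xi)\frac{(\xi-q)^2}{(\xi-\xi_1)(\xi-\xi_2)}
\]
belongs to $\cP^Q$ and vanishes at $q$, while $F\tilde F\ge0$ at every atom. Orthogonality forces $(\xi-q)F$ to vanish on $2p\ZZ$, which contradicts Lemma \ref{lem:samp}. Hence all zeros of $F$ are real, and each closed interval between consecutive atoms contains at most one free zero.

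In particular $F$ has at most one zero $\xi_0$ in $(\frac12,\frac32)$. Put $F_1=F/(\xi-\xi_0)$ if there is one, and $F_1=F$ otherwise. Then $\|F_1\|_\Lambda\le2$ and $|F_1(q)|\ge\|e_q\|/q$. By Hadamard's theorem,
\[
F_1(1+\xi)=F_1(1)\,e^{\beta\xi}\prod_j(1-\xi/x_j)e^{\xi/x_j},\qquad\beta,x_j\in\RR,\quad|x_j|\ge\tfrac12 .
\]
The zeros of $F_1$ include all non-squares in $\mathcal O\cap[2,Q]$. On the negative axis there is at most one zero between consecutive points of $2p\ZZ$. Thus
\begin{equation}\label{eq:excess}
\sum_{|x_j|\le Q}\frac1{x_j}\ge\frac1p\log Q-\frac1{2p}\log Q-C .
\end{equation}
Let $X=\log|F_1(q)/F_1(1)|$. We have $(1-s)e^s\le1$ for $s\le1$, and at most $C_q$ of the $x_j$ lie in $(0,q-1)$. Therefore
\begin{equation}\label{eq:X}
X\le(q-1)\beta+C_q .
\end{equation}
We now evaluate the product at $\xi=Qe^{i\pi/3}$. With $s=Q/x_j$, the logarithm of the modulus of the $j$-th factor is $\frac12(\log(1-s+s^2)+s)$. This is non-negative for $|s|\le1$, and at least $s/2$ for $|s|\ge1$. It follows that
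\[
\frac Q2\Big(\beta+\sum_{|x_j|\le Q}\frac1{x_j}\Big)\le\log\Big|\frac{F_1(1+Qe^{i\pi/3})}{F_1(1)}\Big|\le C_qQ+X,
\]
where the last inequality uses Lemma \ref{lem:samp}(1) and $|F_1(q)|\ge e^{-C_qQ}$. Combining this with \eqref{eq:excess} and \eqref{eq:X} gives
\[
\Big(1-\frac{2(q-1)}Q\Big)X\le-\frac{q-1}{2p}\log Q+C_q .
\]
Since $q-1\ge2p$, we obtain $X\le-\log Q+C_q$ for large $Q$. As $|F_1(1)|\le2\|e_1\|$, the claim follows.

\emph{Step 3: conclusion.} Let $\Lambda\|e_1\|^2=A$ and fix $L>1$. We claim that $\int_{|\xi-1|\le L}|F|^2d\mu_\Lambda\to0$ as $Q\to\infty$, uniformly on the unit ball of $\cP^Q$. These balls are bounded in $\cP_a$. A weak limit of their elements vanishes at all non-squares in $\mathcal O$, so it is zero by Lemma \ref{lem:samp}(3). This deals with the first sum in $\mu_\Lambda$. For the second, Step 2 gives $\Lambda|F(q)|^2\le C_qAQ^{-2}$ for each $q\in\mathcal S$.

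Now let $\|F\|_\Lambda\le1$ and $F(1)=0$. The function $F/(1-\xi)$ lies in $\cP^Q$ and agrees with $F$ at $0$. All atoms are at distance at least $1$ from the point $1$, so its squared norm is at most $o(1)+L^{-2}$. Since $L$ is arbitrary, the norm of $e_0$ on $\ker e_1$ is $o(\|e_0\|)$. That norm equals $\dist(e_0,\CC e_1)$.
\end{proof}

\subsection{The range of \texorpdfstring{$M$}{M}}

\begin{prop}\label{prop:poly}
For $0<\theta<1$ there is a finitely supported $\zeta$ with $\arg\overline{M(\zeta)}>\pi-2\theta$.
\end{prop}

\begin{proof}
Let $A$, $Q$ and $\Lambda$ be as in Lemma \ref{lem:par}. Let $\mathsf D$ consist of the $d$ with $2\le d\le Q$ and, in the open case, of all even $d$ as well. For $0<\rho<1$ set $\zeta_d=(-1)^d\tilde\zeta_d$, where
\[
\tilde\zeta_1=\exp(2ie^{i\theta}/\Lambda),\qquad\tilde\zeta_d=\rho\ \text{ for }d\in\mathsf D,\qquad\tilde\zeta_d=0\ \text{ otherwise}.
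\]
The terms of \eqref{eq:model} with $q=k^2d$ become
\begin{equation}\label{eq:terms}
\frac{\Cay(\tilde\zeta_d^k)}{2\sqrt q}\,|F^\sharp(q)+(-1)^qG(q)|^2+\frac{\Cay(-\tilde\zeta_d^k)}{2\sqrt q}\,|F^\sharp(q)-(-1)^qG(q)|^2 .
\end{equation}
In this proof, constants may depend on $\theta$ but not on $A$, $Q$ or $\rho$. By \eqref{eq:sector}, all coefficients lie in the sector $0\le\arg\le\pi-\theta$. We have $|\Cay(\tilde\zeta_d^k)|\ge c$ and $|\Cay(-\tilde\zeta_d^k)|\le C$, and
\begin{equation}\label{eq:cot}
\Cay(\tilde\zeta_1^k)=-\cot(ke^{i\theta}/\Lambda)=\frac\Lambda k\,e^{i(\pi-\theta)}+O(1).
\end{equation}
So the form dominates $\sum_{q\in\ZZ}\langle q\rangle^{-1/2}|F^\sharp(q)+(-1)^qG(q)|^2$, in which the term $q=0$ vanishes on $\cQ$. By Lemma \ref{lem:samp}, the form is uniformly coercive. In the open case, we apply that lemma to $F^\sharp+G$ on $2\ZZ$ and to $F^\sharp-G$ on $1+2\ZZ$.

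Let $\rho\to1$. For $d\in\mathsf D$, the first coefficient in \eqref{eq:terms} tends to $i\infty$ and the second to $0$. Weak limits of the Lax--Milgram solutions therefore lie in the subspace
\[
\cQ'=\{(F,G)\in\cQ:\ F^\sharp(q)+(-1)^qG(q)=0\text{ for all }q=k^2d\text{ with }d\in\mathsf D\}.
\]
Testing against elements of $\cQ'$, we find that $M(\zeta)\to\cN^{-1}[e_0]$. Here $\cN$ is the form on $\cQ'$ obtained by deleting the terms with $d\in\mathsf D$.

We identify $\cQ'$ with $\cP^Q$, using that $\sin(qa)\neq0$ for $q\neq0$. In the closed case this is immediate. In the open case $F^\sharp+G$ vanishes at all positive $q\equiv2\pmod4$. Since $4b<\pi$, Lemma \ref{lem:samp}(3) gives $G=-F^\sharp$, and the remaining conditions say that $F$ vanishes on $\mathcal Z_Q$. Conversely, $(F,-F^\sharp)\in\cQ'$ for all $F\in\cP^Q$, because $2a<b$.

On $\cP^Q$, the first terms in \eqref{eq:terms} with $d=1$ add up to
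\[
\frac{p^2}2\sum_{k^2\in\mathcal O}\frac{\Cay(\tilde\zeta_1^k)}k\sin^2(k^2a)\,|F(k^2)|^2,
\]
and all other terms of $\cN$ together are bounded by $C\|F\|^2$. Let $\cN_1$ be obtained from $\cN$ by replacing $\Cay(\tilde\zeta_1)$ with $i$ in the term $k=1$ of this sum. Then
\[
\cN=\cN_1+\beta_1|F(1)|^2,\qquad\beta_1=\tfrac12p^2\sin^2(a)\,(\Cay(\tilde\zeta_1)-i).
\]
By \eqref{eq:cot}, both forms are uniformly coercive for $\|\cdot\|_\Lambda$, and $\cN_1$ is uniformly bounded for this norm. Write $\hat e_j=e_j/\|e_j\|$. Then $|\cN_1^{-1}[\hat e_1]|\ge c$. Since $\|e_1\|\le C$, the formula for a rank one perturbation gives
\[
\frac1{\cN^{-1}[\hat e_1]}=\beta_1\|e_1\|^2+\frac1{\cN_1^{-1}[\hat e_1]}=\tfrac12p^2\sin^2(a)\,A\,e^{i(\pi-\theta)}+O(1).
\]
Fix $A$ so large that this number has argument within $\theta/2$ of $\pi-\theta$. Lemma \ref{lem:par} and uniform coercivity show that $\cN^{-1}[\hat e_0]-\cN^{-1}[\hat e_1]\to0$ as $Q\to\infty$. Hence $\arg\overline{M(\zeta)}>\pi-2\theta$ if we take first $Q$ large and then $\rho$ close to $1$. By continuity we may finally replace all but finitely many $\zeta_d$ with $0$.
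\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
We use Bohr's correspondence between almost periodic functions and functions on an infinite polydisc (see \cite{HLS}). Take $\zeta$ from Proposition \ref{prop:poly}, with $2\theta<\gamma$. Choose $\sigma>0$ such that $|\zeta_d|\le e^{-\sigma\sqrt d}$ for all $d$. The function $\arg\overline M$ is harmonic in each variable. By the maximum principle, we may move the variables one at a time to the circles $|\zeta_d|=e^{-\sigma\sqrt d}$ without decreasing it. By continuity, the product of these circles contains a point $\zeta^*$ with $\arg\overline{M(\zeta^*)}>\pi-2\theta$.

Put $M_0=|M(\zeta^*)|$. Then $|M/M_0+1|<\gamma$ on a non-empty open subset of this torus. The numbers $\sqrt d$ are linearly independent over $\mathbb Q$. By Kronecker's theorem, the linear flow with orbit $T\mapsto\zeta(T+i\sigma)$ is therefore minimal. The times it spends in a non-empty open set are thus relatively dense.
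\end{proof}

\section{The resolvent at complex heights}\label{sec:res}

We look for eigenfunctions invariant under $(x,y)\mapsto(-x,-y)$. Let $P_+$ be the part of the polygon in $\{y>0\}$. Such eigenfunctions correspond to those of the operator $H$ on $L^2(P_+)$ defined by the form $\int|\nabla u|^2$ on
\[
\{u\in H^1(P_+):\ u(x,0)=u(-x,0)\text{ for }|x|<a\}.
\]
In the closed case, all references to the chimney are to be ignored.

Fix $a,b,\vartheta$ as in Section \ref{sec:model}, and fix $\alpha$. Fix also $0<r<1/4$, $0<\ep<1$, $K\ge1$, $\sigma>0$ and $\tau\in\RR$. Constants in this section may depend on all of these. We let $m\to\infty$ along a sequence of integers, and consider polygons with parameters $a_m\to a$ and $b_m\to b$ such that
\begin{equation}\label{eq:tune}
ma_m\in\delta_m+2\pi\ZZ,\qquad(2m)^{1/4}\delta_m\to\tau,\qquad mb_m/\pi\to\vartheta\ \ (\mathrm{mod}\ 1).
\end{equation}
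The spectral parameter is
\[
z=E+i\ep,\qquad E=m^2-K^2 .
\]
The transverse modes are the normalised functions $\cos(\omega(x+a_m))$. Their frequencies are $\omega=j$ in $R$ and $\omega=j\pi/b_m$ in the chimney, for $j=0,1,\dots$. To each mode we attach $\kappa=(\omega^2-z)^{1/2}$, with $\Re\kappa>0>\Im\kappa$. We call the mode $j=m$ of $R$ \emph{slow}, and all others \emph{fast}. For the fast modes,
\[
|\kappa|^2=(1+o(1))\,|\omega^2-m^2|\ge cm .
\]

\subsection{Analytic continuation}
Let $w,l\in[3r,1/r]$. Remove from $P_+$ the two rectangles where $r\le y\le w-r$ and where $w+r\le y\le w+l-r$, and call the remainder $P^0$. Up to translation of its components, $P^0$ does not depend on $w$ or $l$. We denote its top component, at the end of the chimney, by $B$.

Let $\cR(w,l)$ be the compression of $(H-z)^{-1}$ to $L^2(P^0)$. Solving the equation in the removed rectangles shows that $\cR$ is the inverse of the operator associated with the form
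\begin{equation}\label{eq:h}
\mathfrak h(u)=\int_{P^0}\big(|\nabla u|^2-z|u|^2\big)+\sum\frac\kappa2\Big(\tanh\frac{\kappa t}2\,|v+v'|^2+\coth\frac{\kappa t}2\,|v-v'|^2\Big).
\end{equation}
The sum is over the modes of the removed rectangles. Here $t$ is the height $w-2r$ or $l-2r$, and $v,v'$ are the Fourier coefficients of $u$ on the two horizontal edges.

\begin{lemma}\label{lem:cont}
For large $m$, the operator $\cR(w,l)$ extends holomorphically to a neighbourhood of the set
\[
\Re w,\Re l\in[3r,1/r],\qquad0\le\Im w\le2\sigma/\sqrt{2m},\qquad0\le\Im l\le r/2 .
\]
On this set, $0\le\ep\Im\cR\le1$.
\end{lemma}

\begin{proof}
We check that the coefficients of the sum in \eqref{eq:h} have non-positive imaginary parts. If $\omega<m$, write $\kappa=-i\eta$, so that $0<\arg\eta=o(1)$. The coefficients are then positive multiples of $-\eta\tan\phi$ and $\eta\cot\phi$, where $\phi=\eta t/2$. Since $\arg\eta\le\arg\phi<\pi/2$, the claim follows from \eqref{eq:sector}. If $\omega>m$, the coefficients equal $\kappa/2+O(|\kappa|e^{-c|\kappa|})$, and $\Im\kappa=-\ep/(2\Re\kappa)$ dominates the error. For the slow mode, $\kappa^2=K^2-i\ep$ is fixed. The imaginary parts are strictly negative for real $t$, since the coefficients are then integrals of $|u'|^2+\kappa^2|u|^2$. They remain so because $\Im w\to0$.

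Thus $\Im\mathfrak h(u)\le-\ep\|u\|^2$. All but finitely many coefficients have positive real part, so the trace inequality gives
\begin{equation}\label{eq:gard}
\Re\mathfrak h(u)\ge\tfrac12\|\nabla u\|^2-C_m\|u\|^2 .
\end{equation}
Hence $\mathfrak h$ is coercive, and its inverse is holomorphic. Finally, $\Im\langle\cR f,f\rangle\ge\ep\|\cR f\|^2$ gives both inequalities.
\end{proof}

\subsection{The high energy limit}
For $\Im\beta\le0$, let $L_{\beta,w}$ be the operator $-d^2/dy^2$ on $(0,w)$ with the condition $u'(0)=\beta u(0)$. At $y=w$ we impose the Neumann condition in the closed case and the Dirichlet condition in the open case. Let $\mathcal G_{\beta,w}$ be the compression of $(L_{\beta,w}+K^2-i\ep)^{-1}$ to $L^2((0,r)\cup(w-r,w))$. We identify this space with the \emph{slow subspace} of $L^2(P^0)$, by multiplying with the slow mode.

Let $H_B$ be the Neumann Laplacian on the half-strip obtained by prolonging $B$ downwards to infinity, and put
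\[
D_m=\tr\big(\mathbf 1_B\Im(H_B-z)^{-1}\mathbf 1_B\big).
\]
In the closed case $D_m=0$.

\begin{prop}\label{prop:lim}
Let $w_m=(T_m+i\sigma)/\sqrt{2m}$ with $T_m\in\RR$, and fix $l$ with $\Im l>0$. Suppose that $(w_m,l)$ lies in the set of Lemma \ref{lem:cont}, that $w_m\to w$, and that $\zeta(T_m+i\sigma)\to\zeta$ coordinatewise. Then:
\begin{enumerate}
\item the trace of $\Im\cR(w_m,l)$ over the orthogonal complement of the slow subspace is at most $D_m+2+o(1)$;
\item the compression of $\cR(w_m,l)$ to the slow subspace converges in trace norm to $\mathcal G_{\beta,w}$, where $\beta=\tau^2M(\zeta)$.
\end{enumerate}
\end{prop}

It is important that the constant in (1) does not depend on $\sigma$.

\begin{proof}
\emph{Step 1: decoupling the chimney.} Since $\Im l>0$ is fixed, all modes of the chimney satisfy $\Re(\kappa t)\ge c|\kappa|$. In their terms in \eqref{eq:h}, replace $\tanh$ and $\coth$ by $1$. This changes $\mathfrak h$ by a sum of rank one forms of total norm $O(m^{-\infty})$. For both forms, the coefficients with $\omega\le m$ are $O(m)$, so \eqref{eq:gard} holds with $C_m=O(m^2)$. Their inverses are therefore bounded by a power of $m$ from the dual of the form domain to the form domain. Consequently $\cR$ changes by $O(m^{-\infty})$ in trace norm.

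The new terms are $\kappa(|v|^2+|v'|^2)$. So the new operator is the direct sum of $\mathbf 1_B(H_B-z)^{-1}\mathbf 1_B$ and an operator $\cR'$ on $L^2(P^0\setminus B)$. It remains to study $\cR'$.

\emph{Step 2: a formula for $\cR'$.} The set $P^0\setminus B$ consists of three strips of height $r$. For $0<y<r$, let $u_j(y)$ and $u_j^*(y)$ be the Fourier coefficients of $u$ in $R$ at distance $y$ from the bottom and from the top, respectively. We call \emph{channels} the functions $u_{j,\pm}=(u_j\pm u_j^*)/\sqrt2$, together with the Fourier coefficients at height $y$ above the base of the chimney. We index the channels by $\iota$.

Ignore for a moment the matching conditions on $\{y=0\}$ and at the base of the chimney. The form then splits over the channels. In each channel, the homogeneous solution with the correct boundary condition at $y=r$ and with $g'(0)=-1$ is
\[
g(y)=\frac{e^{-\kappa y}+\varrho\,e^{\kappa y}}{\kappa(1-\varrho)}.
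\]
Here $\varrho=\pm e^{-\kappa w_m}$ in the channel $(j,\pm)$, and $\varrho=0$ in the chimney. The resolvent $R_\iota$ of the channel has kernel $\cosh(\kappa\min(y,y'))\,g(\max(y,y'))$. From $\Re(\kappa w_m)=\Re\kappa\Re w_m+|\Im\kappa|\Im w_m$ we obtain
\begin{equation}\label{eq:rho}
|\varrho_{j,\pm}|\le e^{-c\langle m-j\rangle^{1/2}},\qquad|\varrho\,e^{2\kappa y}|\le1\quad(0\le y\le r).
\end{equation}

We express the matching conditions by testing. The trace on $\{y=0\}$ is tested against odd functions $h\in C_c^\infty(-a_m,a_m)$. The jump across the base of the chimney is tested against $h^*(x+a_m)$, where $h^*\in C_c^\infty(-b_m,b_m)$ is even. In the closed case $h^*=0$. Put
\[
S(\omega)=-\sqrt{\tfrac2\pi}\int h(x)\sin(\omega x)\,dx,\qquad S^*(\omega)=\sqrt{\tfrac2\pi}\int_0^{b_m}h^*(x)\cos(\omega x)\,dx .
\]
The conditions become $\sum_\iota u_\iota(0)\overline{X_\iota}=0$, where
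\[
X_{j,\pm}=\frac{h_j\pm h_j^*}{\sqrt2},\qquad h_j=\sin(ja_m)S(j),\qquad h_j^*=S^*(j),
\]
and $X_\iota=-\sqrt{\pi/b_m}\,S^*(\omega)$ in the chimney channel of frequency $\omega$. At frequency $0$ there is an additional factor $1/\sqrt2$, which plays no role. Let $\mathcal F_m$ be the closure of the space of these sequences $X$ in the norm $\|X\|^2=\sum|X_\iota|^2/|\kappa_\iota|$.

Consider the numbers $|\kappa_\iota|g_\iota(0)$, where $g(0)=\Cay(\varrho)/(i\kappa)$. For $\omega>m$ they tend to $1$ uniformly. For $\omega<m$ they stay in a compact subset of the upper half-plane, by \eqref{eq:rho}. The same is true in the two slow channels, as in the proof of Lemma \ref{lem:cont}. So the form $\sum g_\iota(0)X_\iota\overline{Y_\iota}$ is bounded and coercive on $\mathcal F_m$, uniformly in $m$.

Given $f$ supported in finitely many channels, let $X\in\mathcal F_m$ solve
\begin{equation}\label{eq:flux}
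\sum_\iota g_\iota(0)X_\iota\overline{Y_\iota}=-\sum_\iota\Big(\int_0^rg_\iota f_\iota\Big)\overline{Y_\iota}\qquad\text{for all }Y\in\mathcal F_m,
\end{equation}
and put $u_\iota=R_\iota f_\iota+X_\iota g_\iota$. Equation \eqref{eq:flux} says that $u$ satisfies the matching conditions. The boundary term $\sum X_\iota\overline{\varphi_\iota(0)}$ vanishes for every $\varphi$ satisfying them. Hence $u=\cR'f$.

\emph{Step 3: the fast channels.} By \eqref{eq:flux} and coercivity, the diagonal block of $\cR'$ in the channel $\iota$ has kernel $R_\iota(y,y')+\mu_\iota g_\iota(y)g_\iota(y')$, with $|\mu_\iota|\le C|\kappa_\iota|$. Integrating the exponentials and using \eqref{eq:rho}, we find
\[
\int_0^r\cosh(\kappa y)g(y)\,dy=\frac r{2\kappa}+O\Big(\frac{|\varrho|}{|\kappa|}+\frac1{|\kappa|^2}\Big),\qquad\int_0^rg(y)^2dy=O\Big(\frac{|\varrho|}{|\kappa|^2}+\frac1{|\kappa|^3}\Big).
\]
Summing over the fast channels, we have $\sum|\varrho|/|\kappa|=O(m^{-1/2})$ and $\sum|\kappa|^{-2}=O(m^{-1}\log m)$. For $\omega>m$ we have $\Im(1/\kappa)=O(|\kappa|^{-3})$. For $\omega<m$, comparison with $\int_0^m(m^2-\omega^2)^{-1/2}d\omega=\pi/2$ gives $\sum|\kappa|^{-1}\le\pi+b/2+o(1)$. This proves (1).

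\emph{Step 4: the slow channels.} Fix $f$ in the slow subspace. Then $X$ is bounded in $\mathcal F_m$, so the slow data $h_m$, $h_m^*$, $u_m(0)$ and $u_m^*(0)$ are bounded. We pass to a subsequence along which they converge, and let $u_\infty$ be the limit of $u_m(0)$. Equation \eqref{eq:flux} reads
\begin{equation}\label{eq:slow}
\sum_{\iota\text{ fast}}g_\iota(0)X_\iota\overline{Y_\iota}=-u_m(0)\,\overline{h_m(Y)}-u_m^*(0)\,\overline{h_m^*(Y)}.
\end{equation}
Define $F_m(\xi)=-(2m)^{-1/4}S(m-\xi)$ and $G_m(\xi)=(2m)^{-1/4}S^*(m-\xi)$. By \eqref{eq:tune},
\begin{equation}\label{eq:resc}
h_{m-q}=(2m)^{1/4}\sin(qa_m-\delta_m)F_m(q),\qquad h^*_{m-q}=(2m)^{1/4}G_m(q).
\end{equation}
Since $|\kappa_{m-q}|\le C\sqrt m\,\langle q\rangle$, we have
\[
|\sin(qa_m-\delta_m)F_m(q)|+|G_m(q)|\le C\langle q\rangle\|X\|
\]
for integers $q\le m$. By the parity of $S$ and $S^*$, this holds for all integers $q$. Lemma \ref{lem:samp} now gives $|F_m(\xi)|+|G_m(\xi)|\le C\langle\xi\rangle\|X\|$ on $\RR$. In particular, $F_m\in\mathcal E_{a_m}$ and $G_m\in\mathcal E_{b_m}$ are defined for all $X\in\mathcal F_m$ by continuity.

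Along a further subsequence, $(F_m,G_m)$ converges locally uniformly to a pair $(F,G)\in\mathcal E_a\times\mathcal E_b$. For fixed $q\ne0$ we have $|\kappa_{m-q}|/\sqrt{2m}\to\sqrt{|q|}$. So Fatou's lemma and Lemma \ref{lem:samp} show that $(F,G)\in\cP_a\times\cP_b$. Moreover $G(0)=0$, because $h_m^*$ is bounded. Thus $(F,G)\in\cQ$.

Given $\Phi\in\mathcal D_a$ and $\Psi\in\mathcal D_b$, with $\Psi=0$ in the closed case, we test \eqref{eq:slow} against the sequence $Y$ with
\[
S(\omega)=(2m)^{1/4}\big(\Phi(m+\omega)-\Phi(m-\omega)\big),\qquad S^*(\omega)=(2m)^{1/4}\big(\Psi(m+\omega)+\Psi(m-\omega)\big).
\]
For large $m$ it belongs to $\mathcal F_m$. For fixed $q>0$ we have $i\kappa_{m-q}w_m=(T_m+i\sigma)\sqrt q+o(1)$. Hence
\[
\sqrt{2m}\,g_{m-q,\pm}(0)\to n_q^\pm/\sqrt{|q|}\qquad(q\ne0).
\]
In the chimney, the numbers $m-\omega$ converge to the points $\xi$ of $\frac\pi b(\vartheta+\ZZ)$, and $\sqrt{2m}\,g(0)\to n(\xi)/\sqrt{|\xi|}$. By the rapid decay of $\Phi$ and $\Psi$, equation \eqref{eq:slow} becomes
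\[
\cN_\zeta\big((F,G),(\Phi,\Psi)\big)=\tau u_\infty\overline{\Phi(0)}-(2m)^{1/4}u_m^*(0)\overline{\Psi(0)}+o(1),
\]
where the left side is defined by the sums in \eqref{eq:model}.

In the open case, taking $\Psi(0)\ne0$ shows that $u_m^*(0)\to0$, which is the Dirichlet condition at the top. In the closed case $h_m^*=0$, which is the Neumann condition. The test pairs with $\Psi(0)=0$ are dense in $\cQ$, so $F(0)=\tau u_\infty M(\zeta)$. By \eqref{eq:resc},
\[
u_m'(0)=-h_m\to\tau F(0)=\tau^2M(\zeta)\,u_\infty .
\]
Every subsequential limit of the slow part of $u$ is therefore $\mathcal G_{\beta,w}f$. Finally, the slow block of $\cR'$ equals $R_{m,+}\oplus R_{m,-}$ plus a linear combination of the four kernels $g_{m,\pm}(y)g_{m,\pm}(y')$, with bounded coefficients. Each of these operators converges in trace norm, so the strong convergence just proved gives (2).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

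\subsection{Back to real heights}
Let $\phi$ be the unit vector of the slow subspace proportional to $e^{-Ky}\mathbf 1_{(0,r)}(y)$. For an operator $\cR$ with $0\le\ep\Im\cR\le1$, define
\begin{equation}\label{eq:U}
U(\cR)=\big(1-\ep\Im\langle\cR\phi,\phi\rangle\big)+\ep\sum_k\Im\langle\cR\phi_k,\phi_k\rangle,
\end{equation}
where $(\phi_k)$ is an orthonormal basis of $\phi^\perp$ in the space on which $\cR$ acts. All terms are non-negative.

\begin{lemma}\label{lem:1d}
Given $r$ and $\ep$, for every sufficiently large $K$ there is $\gamma>0$ such that $U(\mathcal G_{\beta,w})\le\ep$ whenever $|\beta/K+1|\le\gamma$, $\Im\beta\le0$ and $w\in[3r,1/r]$.
\end{lemma}

\begin{proof}
The operator $L_{-K,w}$ is self-adjoint. Its lowest eigenvalue is $-\kappa^2$, where $\kappa\tanh(\kappa w)=K$ in the closed case and $\kappa\coth(\kappa w)=K$ in the open case. As $K\to\infty$, we have $\kappa^2-K^2\to0$, and the distance from $\phi$ to the ground state tends to $0$. By interlacing, the other eigenvalues are at least $(k\pi/w)^2$, for $k=0,1,\dots$. Their contribution to $\ep\tr\Im\mathcal G_{-K,w}$ is at most $\sum_k(K^2+k^2\pi^2/w^2)^{-2}$, which tends to $0$. Hence $U(\mathcal G_{-K,w})\to0$ uniformly in $w$. For fixed $K$, continuity in $(\beta,w)$ provides $\gamma$.
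\end{proof}

We now choose the constants in the following order. Given $r$ and $\ep$, take $K$ and $\gamma$ from Lemma \ref{lem:1d}, with $e^{-Kr}\le\ep$. These do not depend on $a$, $b$ or $\vartheta$. Then take $\sigma$, $M_0$ and $\mathcal T$ from Theorem \ref{thm:range}, and let $\tau^2=K/M_0$.

\begin{prop}\label{prop:real}
Assume \eqref{eq:tune}, and suppose that $D_m\le D$ for all $m$, with $\ep$ sufficiently small in terms of $D$. Fix $l_1\in[4r,1/(2r)]$ and $0<\rho\le r/4$. Then the following holds for all large $m$ and all $T\in\mathcal T$ with $T/\sqrt{2m}\in[4r,1/(2r)]$. For at least half, in measure, of the real pairs $(w,l)$ with
\[
|w\sqrt{2m}-T|<\sigma,\qquad|l-l_1|<\rho,
\]
the operator $H$ has an eigenvalue in $(E-\ep,E+\ep)$, and every normalised eigenfunction with eigenvalue in $[E-\ep,E+\ep]$ lies within $C_1\sqrt\ep$ of $\CC\psi_{m,K}$ in $L^2(P_+)$. The constant $C_1$ depends only on $r$ and $D$.
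\end{prop}

\begin{proof}
At the point $w=(T+i\sigma)/\sqrt{2m}$, $l=l_1+i\rho$, we have $U(\cR)\le(D+4)\ep$ for large $m$, uniformly in $T$. Otherwise we could extract a subsequence satisfying the hypotheses of Proposition \ref{prop:lim}, with $|\tau^2M(\zeta)/K+1|\le\gamma$, and contradict Lemma \ref{lem:1d}.

By Lemma \ref{lem:cont}, each term of \eqref{eq:U} is non-negative and harmonic in $w$ and in $l$. We apply Lemma \ref{lem:harm} to each term, in each variable, and sum. The mean of $U(\cR)$ over the real pairs in question is then at most $C_0^2(D+4)\ep$. So for at least half of them,
\[
U(\cR)\le2C_0^2(D+4)\ep<\tfrac12 .
\]

Fix such a pair. If $(\lambda_k,u_k)$ are the eigenvalues and an orthonormal eigenbasis of $H$, then for $f\in L^2(P^0)$
\[
\ep\Im\langle\cR f,f\rangle=\sum_k\frac{\ep^2}{(\lambda_k-E)^2+\ep^2}\,|\langle f,u_k\rangle|^2 .
\]
For $f=\phi$ this exceeds $1/2$, so some $\lambda_k$ lies in $(E-\ep,E+\ep)$. Let $u$ be any normalised eigenfunction with eigenvalue in $[E-\ep,E+\ep]$. Its weight in the sum is at least $1/2$. Summing over $f=\phi_k$ gives
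\[
\dist(u|_{P^0},\CC\phi)^2\le2U(\cR).
\]
The mass of $\phi$ in $\{y>r/2\}$ is at most $e^{-Kr}\le\ep$. Hence the mass of $u$ in $P^0\cap\{y>r/2\}$ is at most $C\ep$. We apply Lemma \ref{lem:ode} to each Fourier coefficient of $u$, on the intervals $r/2<y<w$ and $w<y<w+l$. This shows that the mass of $u$ in the removed rectangles is also at most $C\ep$, with $C=C(r,D)$. Finally, the distance from $\phi$ to $\CC\psi_{m,K}$ is $O(|\delta_m|+e^{-Kr})$.
\end{proof}

For $n\ge1$, let $\mathcal U_n$ be the set of parameters for which there are $K\ge n$, $m\ge nK$ and a bounded open interval $J$ with the following two properties. The operator $H$ has an eigenvalue in $J$, and all its normalised eigenfunctions with eigenvalue in $\overline J$ are at distance less than $1/n$ from $\CC\psi_{m,K}$. A polygon with parameters in $\bigcap_n\mathcal U_n$ is scarred.

Each $\mathcal U_n$ is open. Indeed, nearby polygons are related by odd, piecewise affine maps close to the identity. The eigenvalues therefore vary continuously, and by Rellich's theorem the eigenfunctions converge along subsequences.

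\subsection{The octagons}

\begin{proof}[Proof of Theorem \ref{thm:oct}]
We use the closed case, with $a_m=a$ and $D=0$. Fix $r$ and $n$. Choose $\ep$ small enough for Proposition \ref{prop:real}, with $C_1\sqrt\ep<1/n$. Choose the other constants as above, with $K\ge n$.

We first arrange \eqref{eq:tune}. Since $a/\pi$ is irrational, there are infinitely many $k$ with $ka\in\delta+2\pi\ZZ$ and $0<|\delta|<2\pi/k$. For such $k$, let $m=jk$, where $j$ is the integer part of $\big(|\tau|/((2k)^{1/4}|\delta|)\big)^{4/5}$. Then $j\to\infty$, and $\delta_m=j\delta$ satisfies $(2m)^{1/4}|\delta_m|\to|\tau|$. So \eqref{eq:tune} holds along a subsequence, for a suitable sign of $\tau$.

Suppose that $\mathcal T$ meets every interval of length $L$. By Proposition \ref{prop:real}, for large $m$ in our sequence, each subinterval of $[4r,1/(2r)]$ of length $(L+2\sigma)/\sqrt{2m}$ contains a set of $w$ of measure at least $\sigma/\sqrt{2m}$ for which $(a,w)\in\mathcal U_n$. Letting $m\to\infty$, we see that $\{w:(a,w)\in\mathcal U_n\}$ occupies a proportion at least $\sigma/(L+2\sigma)$ of every subinterval of $[4r,1/(2r)]$. By the Lebesgue density theorem it has full measure there. Since $n$ and $r$ are arbitrary, the theorem follows.
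\end{proof}

\subsection{Ergodic polygons}
We use the following result of Kerckhoff, Masur and Smillie \cite{KMS}. Let $\mathcal X$ be a closed subset of the space of polygons with a given number of vertices. Suppose that, for every $k$, the rational polygons whose group of linear reflections has at least $k$ elements are dense in $\mathcal X$. Then the polygons with ergodic billiard flow form a dense $G_\delta$ subset of $\mathcal X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\alpha/\pi$ is a rational number with a large denominator, then $P(a,b,w,l,\alpha)$ is rational with a large reflection group. So the result just quoted applies to every compact box in $\mathcal A$. By Baire's theorem, it remains to show that each $\mathcal U_n$ is dense in $\mathcal A$.

Fix $(a,b_1,w_1,l_1,\alpha)\in\mathcal A$ with $a/\pi$ irrational. Choose $r$ with $w_1,l_1\in(4r,1/(2r))$, and an arbitrarily small $\rho\le r/4$ with $b_1+\rho<\pi/4$.

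We bound $D_m=D_m(b)$ by averaging over the width $b\in[b_1,b_1+\rho]$. After dilation by $1/b$, the half-strip defining $H_B$ becomes a fixed convex domain, with Neumann Laplacian $H_1$. The image of $B$ lies in a fixed bounded set $B_1$. The heat kernel of $H_1$ is bounded by $C/t$ for $t\le1$ (see \cite[Section 2.4]{Da}). So the measure $\nu(J)=\tr(\mathbf 1_{B_1}\mathbf 1_J(H_1)\mathbf 1_{B_1})$ satisfies $\nu([0,s])\le Cs$ for $s\ge1$. For $E\ge1$ it follows that
\[
\int_{b_1}^{b_1+\rho}D_m(b)\,db\le\int\int_{b_1}^{b_1+\rho}\frac{\ep\,db}{(sb^{-2}-E)^2+\ep^2}\,d\nu(s)\le C .
\]
Indeed, the inner integral is at most $C/E$ when $b_1^2E/2\le s\le2E$, and at most $C(s+E)^{-2}$ otherwise. The constant does not depend on $\ep$, $K$ or $m$.

For large $m$, the fractional part of $mb/\pi$ lies in $[\frac14,\frac34]$ for at least a third of the values $b\in[b_1,b_1+\rho]$. One of these values, $b_m$, therefore satisfies $D_m(b_m)\le D:=3C/\rho$.

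With this $D$, choose $\ep$ small enough for Proposition \ref{prop:real}, with $C_1\sqrt\ep<1/n$. Next choose $K\ge n$ and $\gamma$, and then the widths $b_m$. Pass to a subsequence along which $b_m\to b$ and $mb_m/\pi\to\vartheta$ modulo $1$. This determines the model problem of Section \ref{sec:model}, and hence $\sigma$, $\mathcal T$ and $\tau$. Finally choose $a_m=a+O(1/m)$ with $ma_m\in(2m)^{-1/4}\tau+2\pi\ZZ$. This last choice does not affect $D_m$.

Now \eqref{eq:tune} holds. Since $\mathcal T$ is relatively dense, there are $T_m\in\mathcal T$ with $T_m/\sqrt{2m}\to w_1$. For large $m$, Proposition \ref{prop:real} provides a point $(a_m,b_m,w,l,\alpha)\in\mathcal U_n$ whose coordinates are within $\rho$ of those of the given point. This completes the proof.
\end{proof}

\end{document}
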